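\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=25mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{alemma}{Lemma}
\renewcommand{\thealemma}{A.\arabic{alemma}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\AF}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\GM}{\mathbb{G}_{\mathrm m}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\quo}{/\!\!/}

\begin{document}

\title[Semisimple actions of complexity two]{Linearization of semisimple group actions\\ of complexity two}
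\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an action of a connected semisimple group on a complex affine space is linearizable whenever a Borel subgroup has an orbit of codimension at most two. There is no restriction on the group or on the dimension of the space. The main tool is a bound for the poles of invariant vector fields along the null cone. We also show that the Luna strata of a semisimple action with two-dimensional quotient are weighted homogeneous, whatever the complexity.
\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be a connected reductive group over $\CC$, let $B$ be a Borel subgroup, and let $X$ be an affine $G$-variety. The \emph{complexity} $c(X)$ is the codimension of a general $B$-orbit, that is, the transcendence degree of $\CC(X)^B$. The action is \emph{linearizable} if $X$ is equivariantly isomorphic to a $G$-module.

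Kambayashi \cite{Kam79} conjectured that every reductive group action on $\AF^n$ is linearizable. Schwarz \cite{Sch89} found the first counterexamples, and Knop \cite{Kno91} gave counterexamples for every non-trivial connected semisimple group. The problem since then has been to find where the conjecture is true. For connected semisimple groups it holds on $\AF^3$ by Kraft and Popov \cite{KP85}, and on $\AF^4$ by Panyushev \cite{Pan84}. In arbitrary dimension it holds if the quotient $X\quo G$ is a point, by Luna \cite{Lun73}. Kraft and Schwarz \cite{KS92} studied one-dimensional quotients. They proved linearizability for simple groups and in several other cases, and showed that in general such actions have moduli.

For tori the natural parameter is the complexity. Complexity two already contains the linearization of $\GM$-actions on $\AF^3$ \cite{KKMR97}, where the Koras--Russell threefolds arise; see \cite{LP24} for higher dimensions. Arzhantsev and Liendo \cite{AL12} brought the methods of $\mathbb{T}$-varieties to $\SL_2$-actions and proposed to carry them over to other reductive groups. Among their results is the linearizability of a special (horospherical) $\SL_2$-action on $\AF^n$, provided that a canonically associated two-dimensional torus is linearizable.

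Our main result, Theorem~\ref{th:main}, is the following: \emph{every action of a connected semisimple group on $\AF^n$ of complexity at most two is linearizable.} The theorems of Kraft--Popov and Panyushev are the cases $n\le 4$. The result holds for every variety that is stably isomorphic to an affine space, so it is also a cancellation theorem. It is false in complexity four. We do not settle complexity three, nor the case of groups with a central torus (see Remark~\ref{rk:limits}).

The proof produces a torus that commutes with $G$ and contracts the quotient. Section~\ref{sec:one} deals with one-dimensional quotients. By \cite{KS92}, the variety $X$ is glued from two pieces of a module $V$. Using the pencil of $B$-stable divisors, familiar from the theory of complexity one \cite{Tim97}, we encode the gluing by a lattice of rank two. The gluing can then be non-trivial only if an invariant vector field on $V$ has a pole of high order along the null cone. We exclude this in Proposition~\ref{pr:pole}, without classifying the modules $V$.

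Section~\ref{sec:two} deals with two-dimensional quotients, in any complexity. Here the existence of a fixed point is due to Fankhauser \cite{Fan95}, and the quotient is known to be a plane, cf.\ \cite{GKR08}. We show that in suitable coordinates all the Luna strata are weighted homogeneous. Thus the configuration of curves behind the Koras--Russell threefolds cannot occur for a semisimple group. We adapt an argument on top cohomology from compact transformation groups, cf.\ \cite[Ch.~IV]{Bre72}, and then apply the Lin--Zaidenberg theorem. As a by-product we linearize further actions, such as those modelled on the adjoint module of $G_2$.

Throughout, the base field is $\CC$, the group $G$ is connected and semisimple, and $\fg$ is its Lie algebra. We write LND for locally nilpotent derivation.

\section{Preliminaries}

In this section we collect the facts on quotients that we need, and we treat actions with spherical general fibers. From now on $X$ is an affine $G$-variety such that $X\times\AF^m$ is isomorphic, as a variety, to an affine space for some $m\ge0$. Thus $X$ is smooth and contractible, and $\CC[X]$ is factorial with constant units. We denote the quotient morphism by $\pi:X\to Z=X\quo G$.

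\subsection{Quotients and slices}

\begin{lemma}\label{lm:primes}
\begin{enumerate}[$(i)$]
\item The algebra $\CC[Z]$ is factorial, and its primes remain prime in $\CC[X]$. The field $\CC(Z)=\CC(X)^G$ is algebraically closed in $\CC(X)$, and $\dim Z\le c(X)$.
\item Every $G$-stable prime divisor in $X$ is the preimage of a prime divisor in $Z$. The morphism $\pi$ is smooth outside a subset of codimension at least two.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $G$ is connected and has no characters. Hence it preserves each component of a $G$-stable divisor, and the equation of such a component is invariant. It also fixes every rational function with a finite orbit. This gives all the assertions but the last. The critical locus of $\pi$ is $G$-stable. A $G$-stable prime divisor is the scheme-theoretic preimage of its image, so $\pi$ is smooth at its general point by generic smoothness.
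\end{proof}

We use Luna's slice theorem \cite{Lun73} in the following form. Let $G/H$ be the closed orbit in $\pi^{-1}(z)$ and let $N$ be its normal space, an $H$-module. Over an \'etale neighborhood of $z$, the morphism $\pi$ is an \'etale base change of $G\times_HN\to N\quo H$. The conjugacy class of $H$ defines a finite partition of $Z$ into smooth locally closed subsets. We call their connected components the \emph{strata}. Over each stratum $\pi$ is an \'etale locally trivial bundle of $G$-schemes.

Recall that $G/H$ is homotopy equivalent to a closed connected manifold of real dimension $q=\dim_\CC G/H$. Therefore
\begin{equation}\label{eq:top}
H^q(G/H,\FF)=\FF,\quad\text{and}\quad H^i(G/H,\FF)=0\ \text{ for } i>q.
\end{equation}
The next criterion is well known.

\begin{lemma}\label{lm:torus}
Assume that a torus $S$ acts on $X$, commutes with $G$, and satisfies $\CC[Z]^S=\CC$. Then the $G$-action on $X$ is linearizable.
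\end{lemma}

\begin{proof}
The slice theorem for $G\times S$ shows that $X$ is a homogeneous vector bundle over the unique closed orbit. This orbit is contractible, so it is a point by the analogue of \eqref{eq:top}.
\end{proof}

\subsection{Actions with spherical general fibers}

A grading of $\CC[Z]$ is \emph{positive} if it has no negative part and its part of degree zero is $\CC$. In the next proof we rescale structure constants, as in Popov's contraction \cite{Pop86} and in \cite{AB05}.

\begin{proposition}\label{pr:spherical}
Assume that $c(X)=\dim Z$ and that $\CC[Z]$ is positively graded. If all the fibers of $\pi$ over some non-empty $\GM$-stable open set $Z^\circ$ are $G$-isomorphic, then the action is linearizable.
\end{proposition}

\begin{proof}
By Lemma~\ref{lm:primes} we have $\CC(X)^B=\CC(Z)$. Choose an equation for every $B$-stable prime divisor that is not $G$-stable. Distinct monomials in these equations have distinct weights. Let $b_\lambda$ be the monomial of weight $\lambda$ and let $M_\lambda$ be the simple $G$-module it generates. Then
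$$\CC[X]=\bigoplus_\lambda \CC[Z]\otimes M_\lambda,\quad\text{and}\quad b_\lambda b_\mu=b_{\lambda+\mu}.$$
Fix a basis in each $M_\lambda$. The components $M_\lambda\otimes M_\mu\to\CC[Z]\otimes M_\nu$ of the multiplication are given by structure constants in $\CC[Z]$. Let $c_i$ be the non-zero ones, and attach to each the weight $\tau_i=\lambda+\mu-\nu$.

Fix $z_0\in Z^\circ$ and let $z\in Z^\circ$. An isomorphism between the algebras of the fibers over $z$ and $z_0$ acts on $M_\lambda$ by a scalar $t(\lambda)$, and $t$ is multiplicative in $\lambda$. Hence $c_i(z)=t(\tau_i)c_i(z_0)$. In particular, $c_i$ has no zeros on $Z^\circ$. Its divisor is thus $\GM$-stable, and $c_i$ is homogeneous. Moreover, if $\sum n_i\tau_i=0$, then $\prod c_i^{n_i}$ is constant, so $\sum n_i\deg c_i=0$.

It follows that there is a rational linear form $\ell$ on the weights with $\ell(\tau_i)=\deg c_i$ for all $i$. Placing $M_\lambda$ in degree $\ell(\lambda)$ extends the grading of $\CC[Z]$ to a $G$-invariant grading of the algebra $\CC[X]$. We clear denominators and apply Lemma~\ref{lm:torus}.
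\end{proof}

\subsection{The gluing theorem of Kraft and Schwarz}

The following results are proved in \cite{KS92} for any reductive group acting on a smooth acyclic affine variety.

\begin{theorem}[\cite{KS92}]\label{th:KS}
Assume that $\dim Z=1$. Then $Z\simeq\AF^1$, and either the action is linearizable or there is a unique fixed point $x$. In the second case let $V=T_xX$, and identify $Z$ and $V\quo G$ with $\AF^1$ so that the fixed points lie over $0$. Then $X$ and $V$ are $G$-isomorphic over $\AF^1\setminus\{0\}$.
\end{theorem}

\section{Actions with one-dimensional quotient}\label{sec:one}

This section is devoted to the proof of the following theorem.

\begin{theorem}\label{th:one}
If $\dim Z=1$ and $c(X)\le2$, then the action is linearizable.
\end{theorem}

We may assume that we are in the second case of Theorem~\ref{th:KS}. By Proposition~\ref{pr:spherical} we may also assume that $c(X)=2$. Write $\CC[V]^G=\CC[f]$, where $f$ is homogeneous of degree $d$. Theorem~\ref{th:KS} gives an identification
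$$A:=\CC[V][f^{-1}]=\CC[X][f^{-1}].$$
In this section homogeneity refers to the grading of $A$ that comes from $V$. Let $D$ be the Euler derivation of this grading divided by $d$, so that $Df=f$. We put
$$K=\CC(f),\quad \OO=\CC[[f]],\quad \widehat K=\CC((f)),\quad A_K=A\otimes_{\CC[f]}K.$$
Tensor products with $\OO$ are taken over $\CC[f]$.

The slice theorem gives a $G$-isomorphism $\CC[X]\otimes\OO\simeq\CC[V]\otimes\OO$. We make it $\OO$-linear by composing with a substitution $v\mapsto\varepsilon v$, where $\varepsilon\in\OO^*$. We obtain a $G$-equivariant $\widehat K$-algebra automorphism $\alpha$ of $A\otimes\OO$ such that
$$\alpha(\CC[X]\otimes\OO)=\CC[V]\otimes\OO.$$

\subsection{A lattice of rank two}

Let $E=\CC(V)^B$.

\begin{lemma}\label{lm:W}
There is a weight $\mu\ne0$ such that the $B$-semi-invariants of weight $\mu$ in $A_K$ form a two-dimensional $K$-space $W$. The elements of any basis $a,b$ of $W$ are coprime in $A_K$, and $E=K(a/b)$.
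\end{lemma}

\begin{proof}
By the slice theorem, $F=\{f=1\}$ is a homogeneous vector bundle, so it is unirational. Hence $\CC(F)^B$, which has transcendence degree one, is rational. The covering $F\times\GM\to\{f\ne0\}$ identifies $E(f^{1/d})$ with $\CC(F)^B(f^{1/d})$. Thus $E$ is the function field of a form of $\PP^1$ over $K$, and $E=K(u)$ by Tsen's theorem.

Write $u=a/b$ with coprime $a,b\in\CC[V]$. They are $B$-semi-invariants of the same weight $\mu\neq0$. Let $h\in A_K$ be another one. Then $h/b=P(a,b)/Q(a,b)$ for coprime binary forms $P,Q$ over $K$ of the same degree $r$. The elements $P(a,b)$ and $Q(a,b)$ are coprime in $A_K$, so $Q(a,b)$ divides $b$. The weight $(1-r)\mu$ of the quotient must be dominant. Hence either $r=0$, or $r=1$ and the quotient lies in $K$. In both cases $h\in Ka+Kb$.
\end{proof}

We consider the free $\CC[f]$-modules of rank two
$$\Lambda=W\cap\CC[V],\quad\text{and}\quad\Lambda'=W\cap\CC[X].$$
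Both give $W\cap A$ when $f$ is inverted, and $\alpha(\Lambda'\otimes\OO)=\Lambda\otimes\OO$.

\begin{lemma}\label{lm:lattice}
Let $D_1$ be a $G$-invariant locally finite derivation of $A$ with $D_1f=f$ and $D_1\Lambda'\subseteq\Lambda'$. Then the action on $X$ is linearizable.
\end{lemma}

\begin{proof}
Let $\nu$ be the order of vanishing along the prime divisor $\{f=0\}$ of $X$. The elements of a basis $a',b'$ of $\Lambda'$ are linearly independent over $\CC$ in the domain $\CC[X]/(f)$. Since complex binary forms split into linear factors, no non-zero one vanishes on them. Hence, for a binary form $P$ over $K$, the value $\nu(P(a',b'))$ is the least order of a coefficient of $P$.

The automorphisms $g_s=\exp(sD_1)$, $s\in\CC$, rescale $f$ and send a basis of $\Lambda'$ to a basis. So they preserve $\nu|_E$. For a $B$-semi-invariant $h\in\CC[X]$ we have $g_sh/h\in E$, and therefore $s\mapsto\nu(g_sh/h)$ is a homomorphism $\CC\to\mathbb{Z}$. It is zero, so $g_sh\in\CC[X]$. By equivariance $g_s$ preserves $\CC[X]$. The closure of $\{g_s\}$ is a connected commutative algebraic group that commutes with $G$ and acts on $f$ by a non-trivial character. We apply Lemma~\ref{lm:torus} to its maximal torus.
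\end{proof}

\subsection{Invariant derivations}

Let $\fa$ be the Lie algebra of $G$-invariant $K$-derivations of $A_K$. It is spanned over $K$ by homogeneous derivations of $A$.

\begin{lemma}\label{lm:lnd}
If $\fa$ contains a non-zero LND, then the action on $X$ is linearizable.
\end{lemma}

\begin{proof}
Clearing denominators and passing to the top homogeneous component, we get a non-zero homogeneous LND $\eta\in\fa$ of $A$. Suppose that $\eta W=0$, so that $\eta E=0$. Every $B$-semi-invariant $h$ satisfies $\eta h=eh$ with $e\in E$. Then $\eta^kh=e^kh$, so $e=0$. This gives $\eta=0$, a contradiction.

Hence $W\cap A$ has a homogeneous basis $a,b$ over $\CC[f^{\pm1}]$ with $\eta b=a$ and $\eta a=0$. The lattice $\Lambda'$ has a basis $f^ia$, $f^j(b+pa)$ with $p\in\CC[f^{\pm1}]$. It is thus the image of a graded lattice under $\exp(p\eta)$, and Lemma~\ref{lm:lattice} applies to $D_1=\exp(p\eta)D\exp(-p\eta)$.
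\end{proof}

For the rest of the section \emph{we assume that $\fa$ contains no non-zero LND}. The isotypic components of $A_K$ are finite-dimensional over $K$. So the elements of $\fa$ are locally finite, and their nilpotent parts lie in $\fa$. They are therefore semisimple.

For $\xi\in\fa$, let $\bar\xi$ be the traceless part of $\xi|_W$. These operators form a subalgebra $\bar\fa\subseteq\mathfrak{sl}(W)$ without non-zero nilpotent elements, so $\dim_K\bar\fa\le1$. If $\bar\fa\ne0$, we choose a homogeneous $\xi\in\fa$ with $\bar\xi\Lambda\subseteq\Lambda$ and $\bar\xi\Lambda\not\subseteq f\Lambda$. Then
\begin{equation}\label{eq:k}
\bar\xi^{\,2}=cf^k,\quad\text{with}\quad c\in\CC^*,\quad k\ge0,\quad \deg\xi=kd/2.
\end{equation}
Thus $k/2$ is the order of the pole that appears when $\bar\xi$ is normalized to have constant eigenvalues.

\begin{proposition}\label{pr:pole}
In \eqref{eq:k} we have $k\le2$.
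\end{proposition}

We postpone the proof and deduce the theorem first.

\begin{proof}[Proof of Theorem~\ref{th:one}]
The derivation $D'=\alpha^{-1}D\alpha$ preserves $\Lambda'\otimes\OO$. The difference $D'-D$ is $\widehat K$-linear and $G$-invariant, so it lies in $\fa\otimes_K\widehat K$. By Lemma~\ref{lm:lattice}, it suffices to find a $G$-invariant locally finite derivation $D_1$ of $A$ with $D_1f=f$ that preserves $\Lambda'\otimes\OO$.

Assume first that $\bar\fa=0$. Then $D'=D+g$ on $W\otimes_K\widehat K$, for some $g\in\widehat K$. The second exterior power of $\Lambda'$ differs from that of $\Lambda$ by a power of $f$, so it is $D$-stable. This forces $g\in\OO$, and we take $D_1=D$.

Now let $\bar\fa=K\bar\xi$, so that $D'=D+g+h\bar\xi$ on $W\otimes_K\widehat K$, with $g,h\in\widehat K$. Since $\alpha$ normalizes $\fa\otimes_K\widehat K$, equation \eqref{eq:k} gives $\alpha^{-1}\bar\xi\alpha=\pm\bar\xi$. In particular, $\bar\xi$ preserves $\Lambda'\otimes\OO$.

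Adjoin $f^{1/2}$ and choose a homogeneous eigenbasis for $\bar\xi$. In this basis the matrix of $\alpha$ is diagonal or antidiagonal, with entries $m_1,m_2$. So $D'-D$ is diagonal, and its entries differ from $Dm_i/m_i$ by constants. These entries lie in $\CC[[f^{1/2}]]$. Hence
$$g\in\OO,\quad\text{and}\quad hf^{k/2}\in\CC[[f^{1/2}]].$$
If $k\le1$, then $h\in\OO$ and we take $D_1=D$. If $k=2$, then $h\in h_0f^{-1}+\OO$ with $h_0\in\CC$, and we take $D_1=D+h_0f^{-1}\xi$. The derivation $f^{-1}\xi$ has degree zero, so on $W$ it differs from $f^{-1}\bar\xi$ by a constant. Thus $D_1$ preserves $\Lambda'\otimes\OO$. It is locally finite, because it preserves the finite-dimensional homogeneous parts of the isotypic components of $A$.
\end{proof}

\subsection{The bound on the pole}

The idea is that for $k\ge3$ certain identities hold modulo $f^2$. The scheme $\{f^2=0\}$ has the same tangent spaces as $V$, so these identities constrain the general point of $V$.

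\begin{proof}[Proof of Proposition~\ref{pr:pole}]
Assume that $k\ge3$. The operator $\bar\xi$ is nilpotent and non-zero on $\Lambda/f\Lambda$. So $\Lambda$ has a homogeneous basis of the form $b$, $a=\bar\xi b$. These polynomials are coprime and have no invariant factor, and $\deg a=\deg b+kd/2$. The trace of $\xi|_W$ is a constant multiple of $f^{k/2}$, and is zero if $k$ is odd. Hence $\xi b\equiv a \bmod f^2$.

\medskip\noindent\textbf{Step 1:} \emph{The derivation $\xi$ preserves $\CC[V]$, the polynomial $b$ is linear, and $\xi h\in(f^2)$ for every homogeneous $B$-semi-invariant $h\in\CC[V]$ not divisible by $b$.}

Let $u=a/b$. The elements of degree zero in $E=\CC(f,u)$ form the field $\CC(w)$, where $w=f^{k/2}/u$ for $k$ even and $w=f^k/u^2$ for $k$ odd. In both cases $\ord_fw\ge2$, while $\ord_fu=0$. For any homogeneous $B$-semi-invariant $h\in\CC[V]$ we can write
$$\xi h/h=u\,\rho(w),\quad\text{with}\quad\rho\in\CC(w).$$
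Let $p$ be a prime factor of $b$. Along $p$, the function $u$ has a pole and $w$ vanishes. The left-hand side has at most a simple pole along $p$, and has none if $p\nmid h$. Therefore $\rho$ is regular at $0$, and $\rho(0)=0$ if $p\nmid h$. It follows that $\xi h\in\CC[V]$, and that $\xi h\in(f^2)$ if $p\nmid h$. By equivariance $\xi$ preserves $\CC[V]$.

Since $\xi b\notin(f)$, there is a linear $B$-semi-invariant $h$ with $\xi h\notin(f)$. For this $h$ we have $\rho(0)\ne0$. So every prime factor $p$ of $b$ divides $h$, and $u$ has a simple pole along $p$. Thus $b$ is proportional to $h$, which completes the step.

\medskip
Decompose $V=V_1\oplus\dots\oplus V_r$ into simple modules so that $b\in V_1^*$, and put $V_0=\bigoplus_{j\ge2}V_j$. We write $v_j$ for the projection to $V_j$. Let $\varphi:V\to V_1$ be the equivariant polynomial map with $b\circ\varphi=a$. By Step~1,
\begin{equation}\label{eq:cong}
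\xi v_1\equiv\varphi,\quad \xi v_0\equiv0,\quad \xi\varphi\equiv0\pmod{f^2}.
\end{equation}
We record two properties of $\varphi$.
\begin{enumerate}[(a)]
\item The map $\varphi$ is not everywhere proportional to $v_1$. Indeed, $\dim V_1\ge2$, so proportionality would imply $b\mid a$.
\item The polynomial $f$ and the map $\varphi$ are homogeneous in each $v_j$, and the multidegree of $\varphi$ is that of $f^{k/2}v_1$. Indeed, the torus that rescales the $V_j$ commutes with $G$. So it rescales $f$ and $\bar\xi$, and the claim follows from \eqref{eq:k}.
\end{enumerate}

Let $C\subseteq V_1\setminus\{0\}$ be the orbit of highest weight vectors. For $e\in C$, let $\fn_e$ be the nilradical of the parabolic subalgebra that stabilizes $\CC e$, and put
$$V^+(e)=\{v\in V\mid v_1\in\fg e,\ \fn_ev_0=0\}.$$

\medskip\noindent\textbf{Step 2:} \emph{The union of the spaces $V^+(e)$ is dense in $V$. Moreover, if $f(x)=0$ and $\varphi(x)\ne0$, then $\varphi(x)\in C$ and $x\in V^+(\varphi(x))$.}

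Let $I_1\subseteq S^2V_1^*$ and $I_j\subseteq V_1^*\otimes V_j^*$, $j\ge2$, be the $G$-stable complements of the Cartan components. No highest weight vector in them is divisible by $b$, because a product of two linear $B$-semi-invariants lies in a Cartan component. By Step~1, $\xi I_j\subseteq(f^2)$ for all $j\geq 1$. View the elements of $I_j$ as bilinear forms. Using \eqref{eq:cong}, and applying $\xi$ a second time in the case of $I_1$, we get
\begin{equation}\label{eq:quad}
q(\varphi,v_1)\equiv q(\varphi,\varphi)\equiv q'(\varphi,v_j)\equiv0\pmod{f^2}
\end{equation}
for all $q\in I_1$ and $q'\in I_j$, $j\ge2$.

By Kostant's theorem, $I_1$ generates the ideal of $C$, see \cite[\S3.5]{BK05}. Hence the equations $q(e,v_1)=0$ define the tangent space $\fg e$. By Lemma~\ref{lm:cartan}, the equations $q'(e,v_j)=0$ mean that $\fn_ev_j=0$. These linear equations cut out a vector bundle $\widetilde V\subseteq\PP(C)\times V$ over $\PP(C)$ with fibers $V^+(e)$.

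Let $f(x)=0$ and $\varphi(x)\neq0$. Such points exist because $f\nmid a$. By \eqref{eq:quad}, the map $v\mapsto([\varphi(v)],v)$ is a section of $\widetilde V\to V$ over a neighborhood of $x$ in the scheme $\{f^2=0\}$. The tangent space of this scheme at $x$ is $V$. So the differential of $\widetilde V\to V$ is surjective at some point. As $\widetilde V$ is smooth, this morphism is dominant, and the step is proved.

\medskip
Let $\varpi$ be the highest weight of $V_1$, and let $G_1$ be the product of the simple factors of $G$ that act non-trivially on $V_1$. We normalize the invariant form so that the long roots of each simple factor have square length $2$. By Lemma~\ref{lm:weights}, one of the following three cases holds. Each leads to a contradiction.

\medskip\noindent\textbf{Case I:} \emph{Either $f$ does not depend on $v_1$, or $(\varpi,\varpi)>(\varpi,\beta)$ for every root $\beta$.}

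Let $e\in C$ have weight $\varpi$, and let $\lambda$ be a one-parameter subgroup of $G_1$ that corresponds to a positive multiple of $\varpi$. If $\varpi_j$ is the highest weight of $V_j$, then $\lambda$ acts on the vectors of $V_j$ killed by $\fn_e$ with weight a positive multiple of $(\varpi,\varpi_j)$. This is positive unless $G_1$ acts trivially on $V_j$. Under the second hypothesis the weights of $\lambda$ on $\fg e$ are positive too.

Let $v''$ be the projection of $v$ to $V^{G_1}$. Letting $t\to0$ in $f(\lambda(t)v)=f(v)$, we obtain $f(v)=f(v'')$ on $V^+(e)$. Since $G_1$ is transitive on $\PP(C)$, Step~2 gives the same identity on $V$. By (b), the map $\varphi$ then depends only on $v_1$ and $v''$, and it is linear in $v_1$. By Schur's lemma for $G_1$ it is proportional to $v_1$, contrary to (a).

\medskip\noindent\textbf{Case II:} \emph{The polynomial $f$ depends on $v_1$, and $V_1$ is self-dual.}

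The partial gradient $\partial f/\partial v_1$ is a non-zero equivariant map $V\to V_1^*\simeq V_1$. Its composition with $b$ is a non-zero element of $\Lambda$ of degree $d-1<\deg a$. It is thus a constant multiple of some $f^jb$. Comparing degrees gives $j=0$ and $d=2$. By (b), $f$ is a quadratic form on $V_1$ and $\varphi$ depends only on $v_1$.

A maximal compact subgroup of $G$ preserves a real form of $V_1$ on which $f$ is definite. It is transitive on the unit sphere, since invariant polynomials separate its orbits. By the classification of Montgomery--Samelson and Borel \cite[7.13]{Bes87}, the absolutely irreducible connected linear groups with this property are
$$\mathrm{SO}(l)\ (l\ge3),\quad \mathrm{Sp}(l)\cdot\mathrm{Sp}(1),\quad G_2,\quad \mathrm{Spin}(7),\quad \mathrm{Spin}(9).$$
Their isotropy representations on the sphere are $\mathbb{R}^{l-1}$, $\mathbb{H}^{l-1}\oplus\mathbb{R}^3$, $\CC^3$, $\mathbb{R}^7$ and $\mathbb{R}^7\oplus\mathbb{R}^8$. None has a non-zero fixed vector. Since $\varphi(v_1)$ is fixed by the stabilizer of $v_1$, it is proportional to $v_1$ on the real form, and hence everywhere. This contradicts (a).

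\medskip\noindent\textbf{Case III:} \emph{The polynomial $f$ depends on $v_1$, the image of $G$ in $\operatorname{GL}(V_1)$ is $\SL(V_1)$, and $\dim V_1\ge3$.}

Here $C=V_1\setminus\{0\}$, and $\fn_e\subseteq\mathfrak{sl}(V_1)$ consists of the maps $y\mapsto\ell(y)e$, where $\ell$ is a linear form vanishing on $e$. By Lemma~\ref{lm:cartan}, the set
$$M(v_0)=\{e\in C\mid\fn_ev_0=0\}\cup\{0\}$$
is a linear subspace of $V_1$. It is non-zero for general $v_0$, by Step~2.

Suppose that it is a line for general $v_0$. The resulting equivariant rational map $V_0\dashrightarrow\PP(V_1)$ is given by a polynomial map $\varphi_0:V_0\to V_1$ with coprime components. This map is equivariant, as $G$ has no characters. The formulas $\eta v_1=\varphi_0(v_0)$ and $\eta v_0=0$ define a non-zero $G$-invariant LND $\eta$. The invariant $\eta f$ has smaller degree in $v_1$ than $f$ and vanishes at the origin, so it is zero. Thus $\eta\in\fa$, contrary to our standing assumption.

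Hence $\dim M(v_0)\ge2$ for all $v_0$. We claim that $\varphi(x)$ and $x_1$ are linearly independent at some point $x$ of the hypersurface $\mathcal N=\{f=0\}$. Otherwise $\varphi=hv_1$ for a regular function $h$ on $\mathcal N\setminus\{v_1=0\}$. The removed set has codimension at least two in $\mathcal N$, and $\mathcal N$ is Cohen--Macaulay. So $h$ extends to an invariant function on $\mathcal N$, which must be constant. This is impossible, since $a$ and $b$ are linearly independent modulo $f$.

For such a point $x$, Step~2 gives $\varphi(x)\in M(x_0)$. If $x_1\in M(x_0)$, put $e=x_1$. Otherwise take any $e\in M(x_0)\setminus\CC\varphi(x)$. In both cases $\varphi(x)\notin\CC e+\CC x_1$. So some element of $\fn_e$ kills $x_1$ but not $\varphi(x)$. It also kills $x_0$, hence $x$. This contradicts the equivariance of $\varphi$.
\end{proof}

\section{Actions with two-dimensional quotient}\label{sec:two}

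In this section $\dim Z=2$ and the complexity is arbitrary. We let $Z^\circ$ be the open stratum, $F$ the fiber of $\pi$ over a point of $Z^\circ$, and $\Delta=Z\setminus Z^\circ$.

\begin{theorem}\label{th:two}
Assume that $\dim Z=2$.
\begin{enumerate}[$(i)$]
\item There are coordinates $Z\simeq\AF^2$ and a diagonal $\GM$-action with positive weights that preserves every stratum.
\item If $c(X)=2$, or if the group $\Aut_G(F)$ is finite, then the action is linearizable.
\end{enumerate}
\end{theorem}

\subsection{The strata}

The first lemma is known, cf.\ \cite{GKR08}. We recall the argument in our setting.

\begin{lemma}
The surface $Z$ is isomorphic to $\AF^2$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lm:primes}, the preimage of the singular locus of $Z$ in the affine space $X\times\AF^m$ has codimension at least two. General lines miss it, so $Z_{\mathrm{reg}}$ has logarithmic Kodaira dimension $-\infty$. The general fiber of $\pi$ is connected, so $Z_{\mathrm{reg}}$ is also simply connected. By a theorem of Miyanishi \cite{Miy86,GM88}, a factorial affine surface with constant units whose smooth locus has logarithmic Kodaira dimension $-\infty$ is either $\AF^2$ or $\{x^2+y^3+z^5=0\}$. The smooth locus of the latter is not simply connected.
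\end{proof}

For a stratum $S$, let $m(S)$ be the dimension of the closed orbits over $S$.

\begin{lemma}\label{lm:drop}
If a stratum $S$ meets the closure of another stratum $S'$, then $m(S)<m(S')$.
\end{lemma}

\begin{proof}
Let $(H,N)$ be the slice at a point of $S\cap\overline{S'}$. The cone $N\quo H$ is smooth, so it is a plane. By Lemma~\ref{lm:primes} and homogeneity, $N\to N\quo H$ is smooth outside codimension two. Every prime divisor of the normal surface $N\quo H^\circ$ is dominated by a divisor of $N$. So the finite morphism $N\quo H^\circ\to N\quo H$ is unramified in codimension one. By purity it is \'etale, and hence an isomorphism.

Thus $H$ acts trivially on $N\quo H^\circ$, and so on $N^{H^\circ}$. The stabilizer of a vector of $N$ is therefore either $H$ or a subgroup of smaller dimension.
\end{proof}

The Lin--Zaidenberg theorem \cite{ZL83}, in the form given in \cite[\S1.1]{AZ13}, says that a connected and simply connected reduced curve in $\AF^2$ is given in suitable coordinates by
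\begin{equation}\label{eq:LZ}
y\,p(x)=0,\quad\text{or}\quad x^{\epsilon}y^{\epsilon'}\prod_i(y^a-\kappa_ix^b)=0,
\end{equation}
where $\epsilon,\epsilon'\in\{0,1\}$ and $a,b\ge1$ are coprime. A smooth such curve can be taken to be $\{y=0\}$.

We also use the standard homotopy property of constructible sheaves. Let a $\GM$-action contract an affine variety $Y$ onto its fixed locus $Y^0$, and let the sheaf $\mathcal F$ be constructible for a $\GM$-stable stratification. Then
\begin{equation}\label{eq:contr}
H^*(Y,\mathcal F)=H^*(Y^0,\mathcal F).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:two} $(i)$]
We may assume that $\Delta\ne\emptyset$, so that $m_0=m(Z^\circ)\ge1$. Let $\HH^q=R^q\pi_*\FF$. These sheaves are locally constant on the strata. By the slice theorem, their stalks are the cohomology groups of the closed orbits. The Leray spectral sequence $E_2^{p,q}=H^p(Z,\HH^q)$ converges to the cohomology of a point. By Artin's vanishing theorem, $E_2^{p,q}=0$ for $p>2$.

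By \eqref{eq:top} and Lemma~\ref{lm:drop}, we have $\HH^q=0$ for $q>m_0$, and $\HH^{m_0}$ is the extension by zero of the constant sheaf on $Z^\circ$. No differential enters or leaves $E_2^{1,m_0}$ or $E_2^{2,m_0}$. Hence
$$H^1(Z,\Delta;\FF)=H^2(Z,\Delta;\FF)=0.$$
So $\Delta$ is connected and $H^1(\Delta,\FF)=0$. If $\Delta$ is a point we are done. Otherwise it is an affine curve, homotopy equivalent to a graph, and thus simply connected. We choose coordinates as in \eqref{eq:LZ}.

In both cases of \eqref{eq:LZ}, some $\GM$-action preserves $\Delta$ and contracts $Z$ into $\Delta$. By \eqref{eq:contr}, the extension by zero of a local system on $Z^\circ$ has no cohomology. Therefore $E_2^{p,q}=H^p(\Delta,\HH^q)$, which vanishes for $p>1$. The spectral sequence degenerates, and
\begin{equation}\label{eq:van}
H^1(\Delta,\HH^q)=0\quad\text{for all } q.
\end{equation}

Let $\Xi$ be the union of the zero-dimensional strata. The stratification is locally a product along each stratum, so $\Xi$ contains the singular points of $\Delta$. We claim that $\Xi$ has at most one point.

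Suppose not. The closure of each one-dimensional stratum is homeomorphic to $\CC$ and meets $\Xi$. Call the stratum \emph{inner} if its closure contains at least two points of $\Xi$. Since $\Delta$ is connected, every point of $\Xi$ lies in the closure of an inner stratum. Let $\Delta'$ be the union of $\Xi$ and the inner strata. Each remaining stratum of $\Delta$ is a copy of $\CC^*\subseteq\CC$, and the extension by zero of a local system on it has no cohomology. So \eqref{eq:van} holds for $\Delta'$ as well.

Let $q$ be the largest value of $m$ on the inner strata. By \eqref{eq:top} and Lemma~\ref{lm:drop},
$$H^1(\Delta',\HH^q)=\bigoplus_{S\text{ inner},\ m(S)=q}H^1(\overline S,\overline S\cap\Xi;\FF)\ne0.$$
This contradiction proves the claim.

If $\Delta$ is singular, it now has exactly one singular point. By \eqref{eq:LZ} it is weighted homogeneous with respect to this point, which is $\Xi$. If $\Delta$ is smooth, it is a coordinate line, and a translation gives $\Xi\subseteq\{0\}$. In both cases all the strata are $\GM$-stable.
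\end{proof}

\subsection{Lifting the grading}

\begin{proof}[Proof of Theorem~\ref{th:two} $(ii)$]
If $c(X)=2$, the result follows from $(i)$ and Proposition~\ref{pr:spherical}.

Assume that $L=\Aut_G(F)$ is finite. The isotypic components of $\CC[F]$ are finite-dimensional, so an invariant vector field on $F$ integrates to a one-parameter subgroup of $L$. It is therefore zero. The bundle $X^\circ=\pi^{-1}(Z^\circ)\to Z^\circ$ is associated with a finite \'etale $L$-torsor. After we replace $\GM$ by a finite cover, its action on $Z^\circ$ lifts to this torsor, and so to $X^\circ$. Let $\delta$ be the corresponding invariant vector field on $X^\circ$.

At a general point of a curve in $\Delta$, the slice is $N'\oplus\CC$, where $H$ acts trivially on $\CC$ and $\CC[N']^H=\CC[g]$. Let $t$ be the coordinate on $\CC$. Then $g,t$ are \'etale coordinates on $Z$, and $\Delta=\{g=0\}$. The vector field of the $\GM$-action on $Z$ is tangent to $\Delta$, so it is a combination of $g\partial_g$ and $\partial_t$ with regular coefficients. These two fields lift to invariant vector fields on $G\times_H(N'\oplus\CC)$, the first by the Euler field of $N'$. An invariant lift is unique, so $\delta$ is regular over the general point of the curve.

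By Lemma~\ref{lm:primes}, $\delta$ is regular outside codimension two, and hence on $X$. So $\CC[X]$ is a graded subalgebra of $\CC[X^\circ]$, and Lemma~\ref{lm:torus} applies.
\end{proof}

\section{Actions of complexity two}

In this section we put the two cases together and discuss the range of the result.

\begin{theorem}\label{th:main}
Let $X$ be a variety such that $X\times\AF^m$ is an affine space for some $m\ge0$. If a connected semisimple group $G$ acts on $X$ with complexity at most two, then $X$ is equivariantly isomorphic to a $G$-module. In particular, every such action on $\AF^n$ is linearizable.
\end{theorem}

\begin{proof}
By Lemma~\ref{lm:primes}, $\dim Z\le c(X)\le2$. For $\dim Z=0$, $1$ and $2$ we apply Lemma~\ref{lm:torus} with the trivial torus, Theorem~\ref{th:one} and Theorem~\ref{th:two}, respectively.
\end{proof}

For a non-trivial action of $G$ on an affine variety, the general $B$-orbit has dimension at least two. So the theorem covers all the actions on $\AF^n$ with $n\le4$. Theorem~\ref{th:two} also reaches some actions of larger complexity.

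\begin{corollary}
Let $G$ act on $\AF^n$ with a fixed point. The action is linearizable if the tangent module at this point is one of the following: the adjoint module of a group of rank two, the $\SL_3$-module of ternary cubics, or the $26$-dimensional simple $F_4$-module.
\end{corollary}

\begin{proof}
By the slice theorem, the action and its tangent module have quotients of the same dimension and the same general fiber. In these modules the quotient is a plane, and the general fiber is an orbit $G/H$ with $N_G(H)/H$ finite.
\end{proof}

\begin{remark}\label{rk:limits}
Let $Y\times\AF^2\simeq\AF^n$, and let $\SL_2$ act tautologically on the second factor. This action is special in the sense of \cite{AL12}. It has complexity $\dim Y$, and its fixed locus is $Y$. For the fourfold $Y\not\simeq\AF^4$ constructed in \cite{OAI26}, it is a non-linearizable action of complexity four on $\AF^6$. In the same way, the case of complexity three contains the question whether $Y\times\AF^2\simeq\AF^5$ implies $Y\simeq\AF^3$. Our method says nothing about this question. It also does not apply to tori, for which Lemmas~\ref{lm:primes} and~\ref{lm:drop} fail.
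\end{remark}

\section*{Appendix: Two computations with weights}

Here we prove the two elementary lemmas used in the proof of Proposition~\ref{pr:pole}. Let $V_1$ and $V_2$ be simple $G$-modules with highest weights $\varpi\ne0$ and $\varpi_2$. The long roots of each simple factor have square length $2$.

\begin{alemma}\label{lm:cartan}
Let $e\in V_1$ be a highest weight vector and let $y\in V_2$. Then $e\otimes y$ lies in the Cartan component of $V_1\otimes V_2$ if and only if $\fn_ey=0$. In this case every weight $\nu$ that occurs in $y$ satisfies $(\varpi,\nu)=(\varpi,\varpi_2)$.
\end{alemma}

\begin{proof}
Let $\Omega=\sum X_i\otimes X^i$, where $X_i$ and $X^i$ are dual bases of $\fg$. The Cartan component is the eigenspace of $\Omega$ for the eigenvalue $(\varpi,\varpi_2)$. Write $y=\sum y_\nu$ as a sum of weight vectors. With suitably normalized root vectors,
$$\Omega(e\otimes y)=\sum_\nu(\varpi,\nu)\,e\otimes y_\nu+\sum_{\beta>0}X_{-\beta}e\otimes X_\beta y.$$
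The vector $X_{-\beta}e$ is non-zero exactly when $\beta$ is a root of $\fn_e$. These vectors and $e$ are linearly independent. So if $e\otimes y$ is an eigenvector, then $\fn_ey=0$. Conversely, the vectors killed by $\fn_e$ form the simple module of highest weight $\varpi_2$ over the Levi subalgebra, whose roots are orthogonal to $\varpi$. This gives the last assertion, and the formula then gives the required eigenvalue.
\end{proof}

\begin{alemma}\label{lm:weights}
Assume that $(\varpi,\varpi)\le(\varpi,\beta)$ for some root $\beta$, and that $V_1$ is not self-dual. Then the image of $G$ in $\operatorname{GL}(V_1)$ is $\SL(V_1)$, and $\dim V_1\ge3$.
\end{alemma}

\begin{proof}
Write $\varpi=\omega_1+\dots+\omega_s$, with one non-zero term for each simple factor acting non-trivially. We number the factors so that $\beta$ belongs to the first. Let $\theta_i$ be the highest root of the $i$-th factor, and let $l_i=(\omega_i,\theta_i)$, a positive integer. By the Cauchy--Schwarz inequality,
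$$l_1\ge(\varpi,\beta)\ge(\varpi,\varpi)\ge\tfrac12(l_1^2+\dots+l_s^2).$$
If $l_1\ge2$ or $s\ge2$, equality holds throughout. Then every $\omega_i$ is proportional to $\theta_i$, and $V_1$ is self-dual.

So $s=l_1=1$, and $\varpi$ is a fundamental weight with $(\varpi,\varpi)\le1$. Fundamental modules that are not self-dual occur only in the types $A_r$, $D_r$ with $r\ge5$ odd, and $E_6$. The square lengths of their highest weights are $i(r+1-i)/(r+1)$, $r/4$, and at least $4/3$, respectively. Among these, only the tautological module of $A_r$, $r\ge2$, and its dual satisfy the bound.
\end{proof}

\end{document}
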